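\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\tDiff}{\widetilde{\mathrm{Diff}}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Mcl}{\mathcal{M}^{\mathrm{cl}}}
\newcommand{\Mq}{\mathcal{M}^{\mathrm{q}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\hq}{/\!\!/}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
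\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Cellular $BF$ theory in families]{Cellular $BF$ theory in families and the rational homotopy type of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend non-abelian cellular $BF$ theory to families of complexes by making its renormalization flow coherent to all orders. The one-loop term of the effective action becomes a higher torsion invariant. We prove that it detects all rational stable families of $h$-cobordisms on a simply connected manifold, apart from those supported in a disc. This gives a rational model for $B\Diff_\partial(M)$ in the concordance stable range, for every simply connected compact manifold $M$. It is obtained from the space of block bundles by imposing the quantum master equation and, in odd dimensions, killing the Borel classes.
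\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we use a finite-dimensional field theory to describe the rational homotopy type of moduli spaces of manifolds.

The field theory is the cellular $BF$ theory of Cattaneo, Mnev and Reshetikhin \cite{CMR}, which grew out of \cite{Mn}. It assigns to a finite regular CW complex $X$ a solution of the quantum master equation on cellular fields. Integrating out fluctuations gives an effective action on cohomology, made of a tree part and a one-loop part. For $X$ simply connected, the tree part is the minimal model of $X$. The one-loop part is then unique up to a canonical transformation, so it says nothing about a single complex.

An aggregation of cells changes the effective action by a canonical transformation. The fourth open question of \cite{CMR} asks to organize these transformations into a renormalization flow, and predicts a connection with higher Reidemeister torsion. We construct this flow, with all its higher homotopies. It gives an effective action for every \emph{family} of complexes. In families the one-loop part carries a great deal of information. The classical master equation classifies fibrations rationally, by Sullivan's theory \cite{Su,SS}, and we show that the quantum master equation plays the corresponding role for smooth bundles.

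The topological problem goes back to the 1970s. One compares smooth bundles with block bundles through the map
\begin{equation}\label{eq:block}
B\Diff_\partial(M)\longrightarrow B\tDiff_\partial(M).
\end{equation}
The target is accessible by surgery theory, and Berglund and Madsen \cite{BM} gave an explicit Lie model for it when $\partial M$ is a sphere. In the concordance stable range the fiber is governed by algebraic $K$-theory \cite{Ha,BL,WW1,Wa1,WJR}. For $M$ simply connected, the rational $K$-groups in question were computed by invariant theory and cyclic homology \cite{DHS,Bu,Go}. These results do not say how the fiber is attached to the base. Without that one does not even get the ranks of the groups $\pi_j\Diff_\partial(M)$.

The attaching map has an abstract description through parametrized Euler characteristics \cite{DWW,WW3}. Naef and Stoll \cite{NSt} found a rational model for the image of the Euler characteristic in Hochschild homology, as a step towards a model of $B\Diff_\partial(M)$. To our knowledge a model of (\ref{eq:block}) itself was not known. We prove that the attaching map is given by the BV Laplacian, together with the Borel classes in odd dimensions.

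Several ideas used below are known in other settings. The BV Laplacian is the non-commutative divergence of \cite{AT,Me}. Naef and Safronov \cite{NS} turn simple homotopy types into volume forms on moduli of local systems. One-loop graphs also enter the study of diffeomorphisms through configuration spaces \cite{NW}. The local cell-by-cell solution of the quantum master equation is the method of \cite{CMR}. Our contributions are its coherent form and the comparison with Waldhausen's spaces of partitions.

\subsection{Main results}

Let $X$ be a simply connected finite complex, and let $H$ be its rational homology shifted down by one. A tree-level effective action is a differential $Q$ on the free Lie algebra on $H$. A one-loop term is a series $q$ of cyclic words of length at least two in $H$. The quantum master equation reads
\[
Q^2=0,\qquad Qq+\dv Q=0 .
\]
Families of solutions of the first equation are classified by a space $\Mcl$, in which the component of $X$ is $B\hAut(X_\bQ)$. Families of solutions of both equations are classified by a space $\Mq$. The homotopy groups of the fiber of $\Mq\to\Mcl$ are the homology groups $\W_j(X)$ of the complex of cyclic words. Reversal of words splits the second equation into two halves, with solution spaces $\mathcal M^{+}$ and $\mathcal M^-$.

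\begin{enumerate}[I.]
\item \textbf{The renormalization flow} (Theorem \ref{thm:flow}). Let $\Sc$ be the category of finite complexes and simple maps, which include aggregations. The effective action extends canonically to a map $Z:B\Sc\to\Mq$. In particular, every PL or smooth bundle with compact fibers has an effective action with coefficients in forms on the base.

\item \textbf{The one-loop term as a higher torsion} (Theorem \ref{thm:torsion}). Let $N$ be a simply connected compact manifold and $\HH^s(N)$ its stable space of smooth $h$-cobordisms. For all $j\ge1$ the one-loop term $\tau$ of $Z$ gives an exact sequence
\[
0\to\pi_j\HH^s(\mathrm{pt})\otimes\bQ\to\pi_j\HH^s(N)\otimes\bQ\xrightarrow{\ \tau\ }\W_j(N)\to0 .
\]
The kernel is the part detected by Igusa--Klein torsion.

\item \textbf{Diffeomorphism groups} (Theorem \ref{thm:diff}). Let $M$ be a simply connected compact manifold of dimension $d$. For $d$ even the map
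\[
B\Diff_\partial(M)\longrightarrow B\tDiff_\partial(M)\times^h_{\Mcl}\mathcal M^-
\]
is a fiberwise rational equivalence over $B\tDiff_\partial(M)$ in the concordance stable range. For $d$ odd the same holds with $\mathcal M^+$, after killing the Borel classes. For $\operatorname{hocolim}_n B\Diff(M\times D^n)$ there is a version with $\Mq$ which holds in all degrees. This yields a dg Lie model and a formula for the rational homotopy groups (Corollary \ref{cor:groups}).
\end{enumerate}

\subsection{Open questions and limits of the paper}
\begin{enumerate}
\item The flow is constructed for all finite complexes, but results II and III need simple connectivity. A version twisted by local systems would be the natural next step.
\item We discard the field-independent term of the action. Its role in families is played by the smooth torsion of \cite{DWW}, which we import and do not derive from cells.
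\item Beyond the stable range one expects graphs with more loops, and $BF$ theory has none.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{sec:alg} translates $BF$ actions into free Lie algebras. Section \ref{sec:gauge} shows that the relevant spaces of gauge fixings are contractible. Section \ref{sec:flow} constructs the flow and proves a gluing formula. Section \ref{sec:wald} recalls what we need from the $K$-theory of spaces. Results II and III are proved in Sections \ref{sec:torsion} and \ref{sec:diff}.

\section{Reminder: $BF$ actions and free Lie algebras}\label{sec:alg}

We work over $\bQ$ with homological grading. The algebra $\Omega_n$ of polynomial forms on $\Delta^n$ lies in degrees $\le0$. Free algebras, their coproducts $\sqcup$ and their tensor products with $\Omega_n$ are completed by word length, which we call \emph{weight}.

For a complex $C$, let $|C|$ be the simplicial vector space of degree zero cycles in $\Omega_\bullet\otimes C$. Then $\pi_j|C|=H_j(C)$ for $j\geq 0$. For a pronilpotent dg Lie algebra $\mathfrak g$, let $\MC(\mathfrak g)$ be the simplicial set of Maurer--Cartan elements of $\Omega_\bullet\otimes\mathfrak g$. Every simplex of $\MC(\mathfrak g)$ is gauge equivalent to a constant one \cite{Hi}.

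\subsection{Divergence and measures}

Let $V$ be a finite-dimensional graded vector space, and $L(V)\subset T(V)$ the free Lie and associative algebras. Let $\Cyc(V)$ be the quotient of $T(V)$ by commutators and by words of length $0$ and $1$. The Lie algebra $\Der(V)$ of derivations of $L(V)$ acts on $\Cyc(V)$.

The augmentation ideal of $T(V)$ is the free module $T(V)\otimes V$. For $\xi\in\Der(V)$, the operator $\xi-\xi\otimes1$ on this module is $T(V)$-linear. Its supertrace is the \emph{divergence} $\dv\xi\in\Cyc(V)$. Since supertraces of commutators vanish,
\begin{equation}\label{eq:cocycle}
\dv[\xi,\eta]=\xi\dv\eta-(-1)^{|\xi||\eta|}\eta\dv\xi .
\end{equation}
So $\Der(V)\ltimes s^{-1}\Cyc(V)$ is a dg Lie algebra with differential $\xi\mapsto-s^{-1}\dv\xi$. Linear derivations have zero divergence.

\begin{definition}
A \emph{model} over $\Omega_n$ is a free Lie algebra on a finitely generated projective graded $\Omega_n$-module, with a differential $Q$ extending that of $\Omega_n$. The weight-raising part of $Q$ is $\Omega_n$-linear, and $\dv Q$ denotes its divergence. A \emph{measure} on the model is an element $q\in\Cyc$ of degree zero with
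\begin{equation}\label{eq:qme}
Qq+\dv Q=0 .
\end{equation}
\end{definition}

Isomorphisms of models transport measures. An isomorphism $\Phi$ is uniquely the product of a linear one and of $e^\xi$, with $\xi$ raising weight. The linear factor acts in the evident way. The other acts by the gauge action of the dg Lie algebra above:
\[
q\longmapsto e^\xi q+\frac{e^\xi-1}{\xi}(\dv\xi).
\]
This is compatible with composition and has the form
\begin{equation}\label{eq:jac}
\Phi_*q=\Phi(q)+\mathrm{Jac}(\Phi).
\end{equation}
The logarithmic Jacobian $\mathrm{Jac}(\Phi)$ does not depend on the differentials. It does not change if one adjoins generators fixed by $\Phi$.

The antipode of $T(V)$ induces an involution $c\mapsto\bar c$ of $\Cyc(V)$, which commutes with derivations and with Lie algebra maps. We write $\Cyc^\pm$ for its eigenspaces and $\dv^\pm$ for the components of the divergence.

\subsection{The simplicial action}

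For a finite simplicial set $X$, let $V(X)$ be the normalized chain complex shifted down by one. It has a generator $x_e$ of degree $\dim e-1$ for each nondegenerate simplex $e$. Transfer of the wedge product along Dupont's contraction gives a model
\[
\LL X=(L(V(X)),Q)
\]
whose linear part is the boundary operator \cite{Mn,CG}. Every simplicial map induces a map of models which is linear on generators. In particular, $Qx_e$ involves only the faces of $e$.

\begin{remark}
Let $\mathfrak g$ be a unimodular Lie algebra. Replace $x_e$ by the $\mathfrak g$-valued field $A_e$, and a cyclic word by the trace of the corresponding product of operators $\mathrm{ad}\,A_e$. A measure $q$ on $\LL X$ gives the action $\sum_e\pm\langle B_e,Qx_e\rangle-i\hbar q$. Equation (\ref{eq:qme}) is the one-loop part of its quantum master equation, and (\ref{eq:jac}) is a canonical transformation. This is the setting of \cite[Section 8]{CMR}.
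\end{remark}

\subsection{Moduli of effective actions}\label{sec:moduli}

Let $\dd_H\subset\Der(H)$ consist of the derivations whose linear part strictly raises degree. Put $\uu_H=\dd_H\ltimes s^{-1}\Cyc(H)$. Both are pronilpotent. Define
\[
\Mcl=\coprod_{H}\MC(\dd_H)\hq GL(H),\qquad \Mq=\coprod_H\MC(\uu_H)\hq GL(H),
\]
where $H$ runs over finite-dimensional graded spaces. Replacing $\Cyc,\dv$ by $\Cyc^\pm,\dv^\pm$ defines $\mathcal M^\pm$. We call $\Mq\to\Mcl$ the \emph{bundle of measures}. Its nonempty fibers are torsors over the spaces $|\Cyc(H)|$.

We use the following facts of rational homotopy theory \cite{SS,La,BFMT}.
\begin{enumerate}[(a)]
\item A model over $\bQ$ is isomorphic to $L_0\sqcup L(E)$. Here $L_0=(L(H),Q)$ is minimal, meaning that $Q$ has no linear part, and $E$ is an acyclic complex.
\item Let $X$ be simply connected. The natural map $X\to\MC(\LL X)$ is a rationalization onto one component. Applying $\MC$ fiberwise identifies the component of $X$ in $\Mcl$ with $B\hAut(X_\bQ)$.
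\item In this case $H=\bQ a\oplus\bar H$, with $|a|=-1$ and $\bar H$ in positive degrees. One can take $Qa=-\frac12[a,a]$ and $Qx=\bar Qx-[a,x]$ for $x\in\bar H$, where $(L(\bar H),\bar Q)$ is Quillen's minimal model.
\end{enumerate}

Put $\W_j(X)=H_j(\Cyc(V(X)),Q)$. A map of models which is a quasi-isomorphism on generators induces a quasi-isomorphism on $\Cyc$, by the weight filtration. So $\W_j(X)$ is a homotopy invariant and can be computed from the minimal model.

\begin{lemma}\label{lem:wheels}
If $X$ is simply connected, then $\W_j(X)=H_j(\Cyc(\bar H),\bar Q)$ for $j\ge-2$. In particular $\W_j(X)=0$ for $-2\le j\le1$. If $X$ is contractible, then $\W_j(X)=0$ for all $j\ge-2$.
\end{lemma}

\begin{proof}
Inner derivations act trivially on cyclic words. Hence $\Cyc(\bQ a)\oplus\Cyc(\bar H)$ is a subcomplex of $\Cyc(H)$. For the quadratic part of $Q$ its inclusion is a quasi-isomorphism. This is dual to the splitting of the cyclic homology of the augmented algebra $H^*(X)$ into those of $\bQ$ and of the augmentation ideal \cite{LQ}. The weight spectral sequence gives the same for $Q$. Finally, $\Cyc(\bQ a)$ is spanned by $a^3,a^5,\dots$, in degrees $\le-3$, and $\Cyc(\bar H)$ lies in degrees $\ge2$.
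\end{proof}

\section{Gauge fixing in families}\label{sec:gauge}

From now on a \emph{complex} $X$ is a finite simplicial set whose nondegenerate simplices are embedded. A map of complexes is \emph{simple} if its realization has contractible point inverses. Equivalently, the preimage of every closed simplex is contractible \cite[Section 2.1]{WJR}. Given a simple map $X\to Y$ and a nondegenerate simplex $y$ of $Y$, we write $X_y$ for the preimage of the closed simplex.

\begin{definition}
A map of models $p:L'\to L$ is a \emph{reduction} if its linear part is surjective with contractible kernel $E$. A \emph{splitting} of $p$ is an isomorphism
\[
\Phi:L\sqcup L(E)\to L'
\]
such that $p\Phi$ is the projection and the linear part of $\Phi|_E$ is the inclusion. Here $L(E)$ has the linear differential.
\end{definition}

Splittings compose. A measure $q$ on $L$ is also a measure on $L\sqcup L(E)$, and so gives a measure $\Phi_*q$ on $L'$. Conversely, a measure $q'$ on $L'$ gives the measure
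\[
\Phi^!q'=(\Phi^{-1}_*q')|_{E=0}
\]
on $L$. Both operations respect composition, and $\Phi^!\Phi_*=\mathrm{id}$. The operation $\Phi^!$ is the BV pushforward: after the canonical transformation $\Phi^{-1}$, the fluctuations of $B$ enter only the quadratic term, and integrating them out sets the fluctuations of $A$ to zero.

For simple maps $X'\to X\to Y$, the map $\LL X'\to\LL X$ is a reduction. A splitting of it is \emph{$Y$-local} if it restricts to a splitting of $\LL X'_y\to\LL X_y$ for every $y$.

\begin{lemma}\label{lem:split}
Let $p$ be a reduction over $\Omega_n$, $n\geq0$. Every splitting over $\partial\Delta^n$ extends over $\Delta^n$. The same holds for $Y$-local splittings.
\end{lemma}

\begin{proof}
After a change of generators in $L'$ we may assume that $p$ is linear; in the simplicial case it already is. Let $V$ be the module of generators of $L$, and $E_r$ the kernel of $p$ in weight $r$. Each $E_r$ is a contractible dg $\Omega_n$-module.

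We construct $\Phi$ on generators by induction on weight. In weight one we correct a module section to a chain map. This is an equation $\partial u=c$ in $\Hom(V,E)$. In weight $r\ge2$, compatibility with the differentials is an equation $\partial u=c$ in $\Hom(V\oplus E,E_r)$. Here $c$ is determined by lower weights, and it is a cycle because the differentials square to zero.

These $\Hom$ modules are contractible. Restriction to $\partial\Delta^n$ is surjective and commutes with a contraction, so its kernel is contractible too. Hence each equation has a solution extending the given one. The resulting $\Phi$ is invertible because its linear part is.

In the local case use the subcomplex of maps which respect all $X_y$. Both $V$ and $E$ are graded by the open simplices of $Y$. So this subcomplex has a finite filtration whose quotients consist of maps from the generators over one open simplex $y$ to the weight $r$ kernel of $\LL X'_y\to\LL X_y$. That kernel is acyclic, since $X'_y$ and $X_y$ are contractible. The same induction applies.
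\end{proof}

\begin{definition}
Let $L$ be a model over $\bQ$, and $H$ the homology of its complex of generators. A \emph{gauge fixing} of $L$ over $\Omega_n$ consists of
\begin{itemize}
\item an $n$-simplex of $\MC(\dd_H)$, viewed as a model $L_{\rm eff}$ over $\Omega_n$;
\item a map $p:\Omega_n\otimes L\to L_{\rm eff}$ whose linear part induces the identity of $H$ in form degree zero;
\item a splitting $\Phi$ of $p$.
\end{itemize}
Gauge fixings form a simplicial set $\mathrm{GF}(L)$.
\end{definition}

Such a map $p$ is automatically a reduction. Modulo forms of positive degree, its linear part is a surjective quasi-isomorphism of bounded complexes of projective modules. Surjectivity and a contraction of the kernel both lift through this nilpotent ideal.

\begin{lemma}\label{lem:gf}
The simplicial set $\mathrm{GF}(L)$ is contractible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:split}, forgetting $\Phi$ is a trivial Kan fibration. It remains to treat the pairs $(L_{\rm eff},p)$. Write $L=L_0\sqcup L(E)$ with $L_0$ minimal. The restriction of $p$ to $L_0$ is an element $g$ of the group $\exp(\Omega_n\otimes\dd_H)_0$. Any $g$ can occur, and it determines the differential of $L_{\rm eff}$. The restriction of $g^{-1}p$ to $E$ is an arbitrary chain map to $\Omega_n\otimes L_0$. So the pairs form the simplicial set
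\[
(\Omega_\bullet\otimes\dd_H)_0\times|\Hom(E,L_0)| .
\]
The first factor is contractible because each simplicial vector space $\Omega^p_\bullet$ is. The second is contractible because $E$ is acyclic.
\end{proof}

\section{The renormalization flow}\label{sec:flow}

\subsection{Families of complexes}

Let $\Sc$ be the category of complexes and simple maps. Aggregations of regular CW complexes map to $\Sc$ by taking nerves of face posets. Indeed, the preimage of a chain of cells $c_0<\dots<c_k$ has the homotopy type of the union of these open cells, which is contractible.

The space $B\Sc$ classifies PL Serre fibrations with compact polyhedral fibers \cite[Section 1.2]{WJR}. To get the classifying map, triangulate the projection, and assign to a simplex of the base the nerve of the poset of simplices mapping onto it. Subfamilies can be triangulated at the same time. A fiberwise simple PL map gives a homotopy of classifying maps. Smooth bundles are included through Whitehead triangulations.

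\subsection{Local measures}

Let $u:X\to Y$ be simple. For a derivation $\xi$ of $\LL X$ preserving all $\LL X_y$, let $\dv_y\xi\in\Cyc(V(X_y))$ be the part of the supertrace which comes from generators over the open simplex $y$. It is the difference of the divergences over $y$ and over $\partial y$. So it satisfies (\ref{eq:cocycle}), and $\dv=\sum_y\dv_y$.

\begin{definition}
A \emph{local measure} for $u$ over $\Omega_n$ is a collection of degree zero elements $q_y\in\Omega_n\otimes\Cyc(V(X_y))$ with
\begin{equation}\label{eq:local}
Qq_y+\dv_yQ=0 .
\end{equation}
Local measures form a simplicial set $\mathrm{Loc}(u)$. The sum $\sum_yq_y$ is a measure on $\Omega_n\otimes\LL X$.
\end{definition}

\begin{lemma}\label{lem:loc}
The simplicial set $\mathrm{Loc}(u)$ is contractible.
\end{lemma}

\begin{proof}
By (\ref{eq:cocycle}), $\dv_yQ$ is a cycle of degree $-1$. Since $X_y$ is contractible, Lemma \ref{lem:wheels} shows that it is a boundary. The solutions of (\ref{eq:local}) form a torsor over $|\Cyc(V(X_y))|$, which is contractible by the same lemma.
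\end{proof}

There are two operations on local measures. A simple map $Y\to Y'$ \emph{coarsens} a local measure: add up the $q_y$ over each open simplex of $Y'$. A $Y$-local splitting $\Phi$ \emph{transports} a local measure: apply (\ref{eq:jac}) with $\dv_y$ in place of $\dv$. The two operations commute, since the cocycles $\dv_y$ add up under coarsening. For the same reason, transport induces $\Phi_*$ on $\sum_y q_y$.

\subsection{Construction of the flow}

\begin{theorem}\label{thm:flow}
There is a canonical map $Z:B\Sc\to\Mq$ whose value at a complex $X$ is the effective action of cellular $BF$ theory on $X$. On the components of simply connected complexes, its composite with $\Mq\to\Mcl$ classifies the fiberwise rationalization of the universal family.
\end{theorem}

\begin{proof}
Define a simplicial category $\mathcal A$. Its objects are simple maps $u:X\to Y$. An $n$-simplex of morphisms from $u$ to $u':X'\to Y'$ is a factorization of $u'$ into simple maps
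\[
X'\xrightarrow{\ f\ }X\xrightarrow{\ u\ }Y\longrightarrow Y',
\]
together with a $Y'$-local splitting $\Psi$ of $\LL f$ over $\Omega_n$. A local splitting stays local when $Y'$ is coarsened, so morphisms compose.

Forgetting the splittings gives a functor to the twisted arrow category of $\Sc$. By Lemma \ref{lem:split} it is a weak equivalence on all morphism spaces. Hence $B\mathcal A\simeq B\Sc$.

Put $F(u)=\mathrm{GF}(\LL X)\times\mathrm{Loc}(u)$. A morphism acts on a gauge fixing by
\[
(L_{\rm eff},p,\Phi)\longmapsto\big(L_{\rm eff},\ p\circ\LL f,\ \Psi\circ(\Phi\sqcup\mathrm{id})\big),
\]
where $f$ identifies the homologies of $X'$ and $X$. It acts on a local measure by coarsening to $Y'$ and then transporting by $\Psi$. This makes $F$ a simplicial functor. Its values are contractible by Lemmas \ref{lem:gf} and \ref{lem:loc}. Therefore $\operatorname{hocolim}_{\mathcal A}F\simeq B\Sc$.

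Now define the effective action $F(u)\to\MC(\uu_H)$ by
\[
\big((L_{\rm eff},p,\Phi),(q_y)\big)\longmapsto\Big(L_{\rm eff},\ \Phi^!\sum_yq_y\Big).
\]
Since $\Psi^!\Psi_*=\mathrm{id}$, it is strictly invariant under the morphisms of $\mathcal A$, given the identification of homologies. So it induces a map $\operatorname{hocolim}_{\mathcal A}F\to\Mq$. This is $Z$.

For $u=\mathrm{id}_X$ the $q_y$ are one-loop building blocks as in \cite[Section 8]{CMR}, and $\Phi^!$ is their BV pushforward. The maps $p$ are compatible with the maps $\LL f$. They form an equivalence from the diagram $X\mapsto\LL X$ to the family of models $L_{\rm eff}$. With fact (b) of Section \ref{sec:moduli}, this proves the last claim.
\end{proof}

\begin{remark}
For a bundle over $B$, the map $Z$ is an action $\widetilde S$ with coefficients in forms on $B$, which satisfies $(d_B-i\hbar\Delta)e^{\frac i\hbar\widetilde S}=0$. Its one-form part generates the canonical transformations along aggregations. The higher forms are the homotopies between their composites.
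\end{remark}

\subsection{Gluing}

In this subsection all fibers are simply connected. Let $X_0\subset X_1$ be an inclusion of families which is a fiberwise homotopy equivalence. Then $Z(X_0)$ and $Z(X_1)$ lift the same map to $\Mcl$. Their difference is a homotopy class of sections of the bundle with fiber $|\Cyc(V(X_1))|$.

\begin{proposition}\label{prop:glue}
Let $X=X_1\cup X_2$ be a union of subfamilies, with intersection $X_0$. Suppose that $X_0\subset X_1$ is a fiberwise homotopy equivalence. Then $Z(X)-Z(X_2)$ is the image of $Z(X_1)-Z(X_0)$.
\end{proposition}

\begin{proof}
Repeat the construction for the category of such triads, with maps which are simple on $X_0$, $X_1$ and $X_2$.

For a morphism, choose a local splitting for $X_0$ and extend it to $X_1$ and to $X_2$. Together these give a local splitting for $X$. Choose also a subcomplex complementary to the kernel $E$ for $X_0$ inside the kernel for $X_1$.

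For an object, choose the following.
\begin{itemize}
\item Gauge fixings and local measures $q_0,q_2$ for $X_0$ and $X_2$.
\item A solution $q_{10}$ of (\ref{eq:local}) on $X_1$, with supertraces taken only over simplices not in $X_0$.
\item An isomorphism $\Psi:\LL X_0\sqcup L(D)\to\LL X_1$, where $D=V(X_1)/V(X_0)$, which is the identity on $\LL X_0$ and lifts the identity of $D$.
\end{itemize}
A morphism transports $\Psi$ by adding the chosen complement to $D$.

All spaces of choices are contractible. The complement and $\Psi$ amount to chain-level sections of surjections onto acyclic complexes. For the other choices the proofs of Lemmas \ref{lem:split}, \ref{lem:gf} and \ref{lem:loc} apply. So we may compute all four maps $Z$ from these data.

Use the local measure $q_0+q_{10}$ on $X_1$ and $q_2+q_{10}$ on $X$. The map $\Psi$ splits a reduction $\LL X_1\to\LL X_0$. Its extension by the identity splits a reduction $\LL X\to\LL X_2$. Use these splittings to induce gauge fixings for $X_1$ and $X$. Then $X_0$ and $X_1$ have the same tree-level effective action, and so do $X_2$ and $X$. By (\ref{eq:jac}), $\Psi_*q_i=q_i+\mathrm{Jac}(\Psi)$ for $i=0,2$. Both differences are therefore represented by the cycle $q_{10}-\mathrm{Jac}(\Psi)$.
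\end{proof}

Let $X$ be a family over $S^j$, $j\ge1$, with a fiber homotopy trivialization $X\simeq S^j\times N$. Then $Z(X)$ lifts to the fiber of the bundle of measures. We call its class
\[
\tau(X)\in\W_j(N)
\]
the \emph{one-loop torsion}. It vanishes for constant families and is invariant under fiberwise simple maps. Proposition \ref{prop:glue} gives two rules.
\begin{enumerate}[(G1)]
\item If $X_0$ and $X_2$ are constant, then $\tau(X)$ is the image of $\tau(X_1)$.
\item If all the inclusions are homotopy equivalences, then $\tau(X)=\tau(X_1)+\tau(X_2)-\tau(X_0)$.
\end{enumerate}

\section{Reminder: partitions and the $K$-theory of spaces}\label{sec:wald}

Let $N$ be a simply connected compact smooth manifold, and $I=[0,1]$. A \emph{partition} of $N\times I$ cuts it into a lower and an upper part, along a hypersurface which is standard near $\partial N\times I$. Turning a partition $x$ upside down gives a partition $x^\flat$.

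Following \cite{Wa1}, let $\HH(N)$ be the space of partitions whose lower part is an $h$-cobordism. Let $\PP^m_k(N)$ be the space of those whose lower part is, up to an $h$-cobordism, a collar with $k$ trivial $m$-handles. Let $h\PP^m_k(N)$ be the nerve of the partial order in which $x\le x'$ if $x'$ lies above $x$ with an $h$-cobordism in between.

Inserting an $h$-cobordism away from the handles gives a sequence
\begin{equation}\label{eq:seq}
\HH(N\times I^n)\to\PP^m_k(N\times I^n)\to h\PP^m_k(N\times I^n),\qquad n\geq 1.
\end{equation}
The composite factors through the contractible space $h\PP^m_0$. There are three stabilizations. The map $\sigma$ multiplies the lower part by an interval. The map $\flat\sigma\flat$ suspends the lower part over $N$ and raises $m$. The third adds a handle. Write $\PP$ and $h\PP$ for the colimits.

\begin{theorem}[Waldhausen \cite{Wa1,Wa2}, Waldhausen--Jahren--Rognes \cite{WJR}]\label{thm:wald}
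The sequences (\ref{eq:seq}) induce a homotopy fiber sequence
\[
\HH^s(N)\to\PP^+\to h\PP^+,
\]
where $+$ is the plus construction. The space $h\PP$ is the colimit of the classifying spaces of self-equivalences of $N\vee\bigvee_kS^m$ under and over $N$. Thus $h\PP^+$ is a component of $A(N)$. In positive degrees $\pi_*\PP^+\cong\pi^s_*(N_+)$, and this group injects into $\pi_*A(N)$.
\end{theorem}

An element $x\in\pi_j\HH(N\times I^n)$ determines a class $[x]\in H_{j+1}(h\PP^m_k,\PP^m_k)$. We say that $z\in H_{j+1}(h\PP^m_k)$ \emph{represents} $x$ if it maps to $[x]$. The boundary map $\partial:\pi_{j+1}A(N)\to\pi_j\HH^s(N)$ is onto, and the Hurewicz image of any $w$ maps to $[\partial w]$. Homology is unchanged by the plus construction and commutes with the colimit. Hence, at a sufficiently late finite stage, the Hurewicz image of $w$ represents $\partial w$. In particular, every $x$ is represented after stabilization.

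Let $R=(T(\bar H),\bar Q)$, a model of $C_*(\Omega N;\bQ)$, and let $\bar R$ be its augmentation ideal. The space
\[
G_k=\MC(\gl_k(\bar R))\hq GL_k(\bQ)
\]
classifies free dg $R$-modules of rank $k$. Take the chains of the lower part relative to $N$, with coefficients in $R$, shifted by $m$. This defines the \emph{linearization} $\lambda:h\PP^m_k\to G_k$, which commutes with the stabilizations.

The trace is a $GL_k$-invariant dg Lie map from $\gl_k(\bar R)$ to the abelian Lie algebra $\bar R/[\bar R,\bar R]=\bar H\oplus\Cyc(\bar H)$. For $j\ge1$ it therefore defines a class
\[
\tr_j\in H^{j+1}\big(G_k;\ H_{j+1}(N;\bQ)\oplus\W_j(N)\big).
\]
We need the classical computation of $A(N)$ \cite{DHS,Bu,Go} with this particular map, so we recall its proof.

\begin{proposition}\label{prop:trace}
For $j\ge1$, the projection to $K(\bZ)$ and $\lambda^*\tr_j$ give an isomorphism
\[
\pi_{j+1}A(N)\otimes\bQ\cong\big(K_{j+1}(\bZ)\otimes\bQ\big)\oplus H_{j+1}(N;\bQ)\oplus\W_j(N).
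\]
\end{proposition}

\begin{proof}
The fiber of $h\PP\to BGL(\bZ)$ is rationally $\MC(\gl(\bar R))$. Its rational homology is computed by the Chevalley--Eilenberg complex. In each degree this complex is built from boundedly many tensor powers of the adjoint representation. By Borel's vanishing theorem \cite{Bo}, only its $GL$-coinvariants contribute to the Serre spectral sequence.

By invariant theory, the coinvariants form the symmetric algebra on the shifted Connes complex of $\bar R$ \cite{LQ}. On the Connes complex the trace induces the projection to $\bar R/[\bar R,\bar R]$. This is a quasi-isomorphism because $R$ is free as a graded algebra \cite{LQ}. Thus
\[
h\PP^+\to BGL(\bZ)^+\times\MC(\bar R/[\bar R,\bar R])
\]
is a rational homology equivalence. Both spaces are simple, so it is an isomorphism on rational homotopy groups.
\end{proof}

\section{The one-loop term as a higher torsion}\label{sec:torsion}

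For $x\in\pi_j\HH(N)$, let $\tau(x)\in\W_j(N)$ be the one-loop torsion of its family of lower parts. It is induced by a map of spaces, so it is additive. Collapsing intervals and collars gives $\tau(\sigma x)=\tau(x)$. Hence $\tau$ is defined on $\pi_j\HH^s(N)$.

For $z\in H_{j+1}(h\PP^m_k)$, let $t(z)$ be the $\W_j(N)$-component of $\langle\lambda^*\tr_j,z\rangle$.

\begin{lemma}\label{lem:key}
Let $m\ge j+4$, and let $z$ represent $x$. Then $\tau(x)=\pm(-1)^m\,t(z)$, where the first sign depends only on $j$.
\end{lemma}

\begin{proof}
We compute the bundle of measures of the family of lower parts over $h\PP^m_k$. The minimal model of $N\vee\bigvee_kS^m$ is $L(H\oplus U)$, where $U$ has a basis $u_1,\dots,u_k$ of degree $m-1$ and $\bar QU=0$. The part of $L(\bar H\oplus U)$ which is linear in $U$ is the free module $R\otimes U$. Up to a shift, this is the linearization.

A matrix $\alpha\in\gl_k(\bar R)$ defines the derivation which vanishes on $H$ and sends $u_i$ to $\sum_l\mathrm{ad}(\alpha_{il})u_l$. For letters $v_1,\dots,v_r\in\bar H$ we have
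\[
\mathrm{ad}(v_1\cdots v_r)u_l=v_1\cdots v_ru_l+(\text{words ending in a letter of }\bar H).
\]
So the divergence of this derivation is the supertrace of $\alpha$ on $R\otimes U$. It equals $(-1)^{m-1}\tr\alpha$, modulo words of length one.

These derivations define over $G_k$ a family of rational spaces under and over $N_\bQ$, whose linearization is the universal module. Terms of higher order in $U$ begin in degree $2m-2$. So, in degrees below $m-1$, linearization is an equivalence from the classifying space of all such families to $G_k$. In these degrees the rationalized family over $h\PP^m_k$ is therefore pulled back from $G_k$ along $\lambda$.

Over $G_k$, the measures which lie in $\Cyc(\bar H)$ are the solutions of
\[
(d+\bar Q)q=(-1)^m\tr\alpha ,
\]
where $d$ is the de Rham differential. They form a principal $|\Cyc(\bar H)|$-bundle classified by $(-1)^m\tr$. By Lemma \ref{lem:wheels} it agrees with the bundle of all measures in degrees below $m-1$. So the bundle of measures over $h\PP^m_k$ has characteristic class $\pm(-1)^mt$ in degree $j+1$.

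Over $\PP^m_k$ the lower parts form a smooth bundle, and Theorem \ref{thm:flow} gives a section $Z$ of the bundle of measures. This section lifts the characteristic class to a relative class in $H^{j+1}(h\PP^m_k,\PP^m_k;\W_j(N))$. The value of the relative class on $[x]$ is the obstruction to extending the section from $S^j$ to $D^{j+1}$. This is the one-loop torsion of $x$ with the handles attached, which equals $\tau(x)$ by (G1). Since $z$ maps to $[x]$, the same value is $\pm(-1)^mt(z)$.
\end{proof}

\begin{theorem}\label{thm:torsion}
For $N$ simply connected and $j\ge1$, the sequence
\[
0\to\pi_j\HH^s(\mathrm{pt})\otimes\bQ\to\pi_j\HH^s(N)\otimes\bQ\xrightarrow{\ \tau\ }\W_j(N)\to0
\]
is exact.
\end{theorem}

\begin{proof}
Let $w\in\pi_{j+1}A(N)$ have Hurewicz image $z$. At a late stage $z$ represents $\partial w$, so $\tau(\partial w)=\pm t(z)$ by Lemma \ref{lem:key}. By Proposition \ref{prop:trace} these elements span $\W_j(N)$. Hence $\tau$ is onto.

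All the groups are finite-dimensional. Theorem \ref{thm:wald} and Proposition \ref{prop:trace} give
\[
\dim\pi_j\HH^s(N)\otimes\bQ=\dim K_{j+1}(\bZ)\otimes\bQ+\dim\W_j(N).
\]
So $\ker\tau$ has the dimension of $\pi_j\HH^s(\mathrm{pt})\otimes\bQ$. This group injects, because $\HH^s$ is a homotopy functor and a point is a retract of $N$. It lies in $\ker\tau$ by (G1), since $\W_j(\mathrm{pt})=0$.
\end{proof}

The next statement is a family version of Milnor's duality formula for Whitehead torsion.

\begin{proposition}\label{prop:dual}
Let $N$ have dimension $d$, and let $x\in\pi_j\HH(N)$. Let $e(x)$ be the family of hypersurfaces which separate the two parts. Then
\[
\tau(e(x))=\tau(x)+(-1)^{d+1}\,\overline{\tau(x)} .
\]
\end{proposition}

\begin{proof}
Apply (G2) to the constant family $N\times I$, cut by $x$. This gives $\tau(e(x))=\tau(x)+\tau(x^\flat)$. It remains to prove
\begin{equation}\label{eq:dual}
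\tau(x^\flat)=(-1)^{d+1}\,\overline{\tau(x)} .
\end{equation}

Up to collapsing intervals, the upper part of $\sigma x$ consists of two copies of $N\times I$ glued along the upper part of $x$. By (G2), $\tau((\sigma x)^\flat)=-\tau(x^\flat)$. Since $\sigma$ raises $d$ by one, (\ref{eq:dual}) for $x$ is equivalent to (\ref{eq:dual}) for $\sigma x$. It is also equivalent to (\ref{eq:dual}) for $x^\flat$. We may therefore stabilize, and assume that $x$ is represented by a class $z\in H_{j+1}(h\PP^m_k)$ with $m\geq j+4$ and $d-m\ge j+4$.

The operation $\flat$ maps the sequence (\ref{eq:seq}) for $m$ to the one for $d-m$. So $z^\flat$ represents $x^\flat$. The manifold $N$ is orientable. By Alexander duality with coefficients in $R$, the linearization of the upper part is dual to that of the lower part (cf.\ \cite{Vo}). The dual is made a left module by the antipode, which models inversion of loops. On $\gl_k(\bar R)$ this duality is $\alpha\mapsto-\bar\alpha^{T}$. Hence $t(z^\flat)=-\overline{t(z)}$. Applying Lemma \ref{lem:key} twice, with the same first sign, we get
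\[
\tau(x^\flat)=\pm(-1)^{d-m+1}\,\overline{t(z)}=(-1)^{d+1}\,\overline{\tau(x)} .\qedhere
\]
\end{proof}

\section{Diffeomorphism groups}\label{sec:diff}

Let $M$ be a simply connected compact smooth manifold of dimension $d$, possibly with boundary. Put
\[
\phi=\Big\lfloor\min\Big(\frac{d-7}2,\frac{d-4}3\Big)\Big\rfloor .
\]
Let $F(M)=\tDiff_\partial(M)/\Diff_\partial(M)$ be the fiber of (\ref{eq:block}).

Suppose that a space $B$ carries a fibration with fiber $M$. Write $B^{\rm q}$ and $B^\pm$ for the homotopy pullbacks of $\Mq$ and $\mathcal M^\pm$ along $B\to\Mcl$. The fiberwise homology defines a map from $B$ to the $K$-theory space of $\bZ$, and hence the \emph{Borel classes} in $H^{4i+1}(B;\bQ)$, $i\ge1$. Let $B^\beta\to B$ be the fibration which kills them. Its fiber is $\prod_{i\ge1}K(\bQ,4i)$.

We use the following known results.
\begin{enumerate}[(K1)]
\item The map $\pi_j\HH(M)\to\pi_j\HH^s(M)$ is an isomorphism for $j\le\phi$ \cite{Ig1}.
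\item There is a fiber sequence $F(M\times I)\to\HH(M)\xrightarrow{e}F(M)$. The first map takes the underlying $h$-cobordism, and the second takes its free end \cite{Ha}. The map $e$ is onto on $\pi_j\otimes\bQ$ for $j\le\phi$ \cite{BL,WW1}.
\item For $1\le j\le\phi$, the group $\pi_jF(D^d)\otimes\bQ$ is $\bQ$ if $d$ is odd and $4\mid j$, and is zero otherwise \cite{FH}. For $j\geq1$, the group $\pi_j\HH^s(\mathrm{pt})\otimes\bQ$ is $\bQ$ if $4\mid j$, and is zero otherwise \cite{Bo}.
\item A smooth bundle over $B$ determines a section of $B^\beta$ \cite{DWW}. Over a sphere this is the \emph{smooth torsion}. It is nonzero on the nonzero classes in (K3), also after they are inserted into a manifold through a disc. Indeed, it is a nonzero multiple of Igusa--Klein torsion up to tautological classes \cite{BDKW}, and the latter torsion is additive and detects these families \cite{Ig2,Ig3}.
\end{enumerate}

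\begin{theorem}\label{thm:diff}
Consider the maps below, defined by the effective action $Z$ and by (K4).
\begin{enumerate}[(a)]
\item Let $B$ classify fibrations with fiber $M$, equipped with a stable vector bundle on the total space which restricts to $TM$ on the fibers. Then
\[
\operatorname{hocolim}_nB\Diff(M\times D^n)\longrightarrow B^{\rm q}\times_BB^\beta
\]
is a rational equivalence on homotopy fibers over $B$. Here diffeomorphisms may move the boundary.
\item Let $B=B\tDiff_\partial(M)$. Then
\[
B\Diff_\partial(M)\longrightarrow
\begin{cases}B^-,& d\text{ even},\\ B^+\times_BB^\beta,& d\text{ odd},\end{cases}
\]
induces an isomorphism on $\pi_j\otimes\bQ$ of the homotopy fibers over $B$, for $1\le j\le\phi$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Restrict diffeomorphisms of $M\times D^n$ to the complement of a collar. This gives a fibration over a space of self-embeddings, whose fiber is the concordance space of $\partial(M\times D^n)$. As $n\to\infty$, general position and immersion theory identify the base with the space of tangential self-equivalences. So the homotopy fiber of the source over $B$ is $\HH^s(M)$, mapping in by attaching $h$-cobordisms to the boundary.

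By (G1), the map on fibers is given by $\tau$ and the smooth torsion. By Theorem \ref{thm:torsion}, $\tau$ is rationally onto, with kernel $\pi_j\HH^s(\mathrm{pt})\otimes\bQ$. By (K3) and (K4), the smooth torsion maps this kernel isomorphically to $\pi_j\prod_iK(\bQ,4i)$.

(b) Put $\epsilon=(-1)^{d+1}$, and tensor all groups with $\bQ$. For $j=1$ both sides vanish, by Cerf's theorem and Lemma \ref{lem:wheels}. Let $2\le j\le\phi$.

The map $Z$ induces on fibers the one-loop torsion $\tau:\pi_jF(M)\to\W_j(M)$. By Proposition \ref{prop:dual},
\[
\tau(e(x))=\tau(x)+\epsilon\,\overline{\tau(x)},\qquad x\in\pi_j\HH(M).
\]
The map $e$ is onto by (K2). The elements $\tau(x)$ fill $\W_j(M)$, by (K1) and Theorem \ref{thm:torsion}. So $\tau$ maps $\pi_jF(M)$ onto the eigenspace $\W_j^\epsilon(M)$. The same argument for $M\times I$ shows that $\tau$ maps $\pi_jF(M\times I)$ onto $\W_j^{-\epsilon}(M)$.

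Now suppose that $\tau(e(x))=0$. Then $\tau(x)\in\W_j^{-\epsilon}(M)$. Subtracting from $x$ a class which comes from $F(M\times I)$, we can arrange that $\tau(x)=0$. By (K2) this does not change $e(x)$. By Theorem \ref{thm:torsion} and (K1), $x$ now comes from $\HH(D^d)$, so $e(x)$ comes from $F(D^d)$. Conversely, $\tau$ vanishes on such classes by (G1). We obtain an exact sequence
\[
\pi_jF(D^d)\to\pi_jF(M)\xrightarrow{\ \tau\ }\W_j^\epsilon(M)\to0 .
\]
For $d$ even the first group is zero by (K3). For $d$ odd the smooth torsion maps it isomorphically to $\pi_j\prod_iK(\bQ,4i)$, by (K3) and (K4). This proves the theorem.
\end{proof}

The fibration $\mathcal M^\epsilon\to\Mcl$ comes from an explicit extension of dg Lie algebras, so the theorem can be restated algebraically. In the model (c) of Section \ref{sec:moduli} we have $\dv Q=0$, and we take $q=0$ as base point. A class in $\pi_j\tDiff_\partial(M)$ gives a derivation $\xi$ of degree $j$ with $[Q,\xi]=0$, defined up to boundaries. Taking its divergence defines
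\[
\dv^\epsilon_j:\pi_j\tDiff_\partial(M)\otimes\bQ\to\W^\epsilon_j(M),\qquad\epsilon=(-1)^{d+1}.
\]

\begin{corollary}\label{cor:groups}
Let $\mathfrak k$ be zero for $d$ even. For $d$ odd let it be the abelian Lie algebra with one generator in each of the degrees $3,7,11,\dots$.
\begin{enumerate}[(a)]
\item Let $\rho:\mathfrak b\to(\dd_H,[Q,-])$ be a dg Lie model for the map from the universal cover of $B\tDiff_\partial(M)$ to $B\hAut(M)$. Give
\[
\big(\mathfrak b\ltimes s^{-1}\Cyc^\epsilon(H)\big)\oplus\mathfrak k
\]
the sum of the internal differentials and $-s^{-1}\dv^\epsilon\circ\rho$. Its truncation to positive degrees is a model for the universal cover of $B\Diff_\partial(M)$ through degree $\phi$.
\item For $1\le j<\phi$,
\[
\pi_j\Diff_\partial(M)\otimes\bQ\;\cong\;\ker\dv^\epsilon_j\ \oplus\ \operatorname{coker}\dv^\epsilon_{j+1}\ \oplus\ \mathfrak k_j .
\]
\end{enumerate}
\end{corollary}

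\begin{proof}
The Borel classes vanish on the universal cover, so $B^\beta$ contributes the product factor modelled by $\mathfrak k$. The functor $\MC$ preserves pullbacks and takes surjections to fibrations. Hence the displayed Lie algebra models the universal cover of the target in Theorem \ref{thm:diff}(b), and (a) follows. Part (b) is the long exact homology sequence of the extension.
\end{proof}

When $\partial M$ is a sphere, one can take $\mathfrak b$ from \cite{BM}. The model is then written entirely in terms of the minimal Lie model of $M$, the class of its boundary and its Pontryagin classes.

\begin{example}
The divergence term does contribute. Let $M$ be a parallelizable thickening of $S^3\vee S^m$, with $m\ge 8$. Then $\bar H$ has generators $x,u$ of degrees $2$ and $m-1$, and $\bar Q=0$. The derivation $u\mapsto[x,[x,u]]$ describes a fibration over $S^5$. Its divergence is $\pm x^2$, which spans $\W_4(M)$. By Theorem \ref{thm:flow}, no nonzero multiple of this fibration comes from a PL bundle with compact fibers. By Theorem \ref{thm:diff}(a), there is a family of $h$-cobordisms over $S^4$ with nonzero one-loop torsion which becomes trivial in $\pi_4B\Diff(M\times D^n)$ for large $n$.
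\end{example}

\end{document}
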